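\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\A}{\mathcal A}
\newcommand{\rd}[1]{\lfloor #1\rfloor_r}
\DeclareMathOperator*{\smax}{smax}
\DeclareMathOperator{\alt}{alt}

\title{Limit shapes for the dimer model with random edge weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study perfect matchings of large regions of a periodic planar bipartite
graph with quenched random edge weights. We prove that, for almost every
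environment and for arbitrary convergent boundary data, the rescaled height
function converges uniformly to a deterministic limit shape. At positive
temperature we assume only that the logarithms of the weights are stationary,
ergodic and integrable. At zero temperature we treat independent integrable
weights with continuous laws. This extends the limit shape theorem of Cohn,
Kenyon and Propp to disordered media. It applies in particular to the Aztec
diamond with i.i.d.\ weights and to the Gamma-disordered Aztec diamond of Duits
and Van Peski. The limit is the unique minimizer of a surface-tension
functional. The main step is to show that the quenched pressure is
differentiable in the magnetic field, so that the surface tension is strictly
convex in the interior of the Newton polygon.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider the dimer model on a $\Z^2$-periodic planar bipartite graph $G$ in
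a random environment $\omega=(\omega_e)$, which assigns a real number to each
edge. The environment is sampled first. A perfect matching $M$ of a finite
region is then drawn with probability proportional to
\[
 \exp\Big(\beta\sum_{e\in M}\omega_e\Big).
\]
For $\beta=\infty$ one takes a matching of maximal weight, called a
\emph{ground state}. We work under one of two hypotheses.
\begin{enumerate}[label=(H\arabic*)]
\item $0<\beta<\infty$, the field $\omega$ is stationary and ergodic under
$\Z^2$, and $\EE|\omega_e|<\infty$.
\item $\beta=\infty$, and the $\omega_e$ are independent and integrable, with
$\Z^2$-periodic laws. Every cycle and every infinite self-avoiding path of $G$
contains an edge whose law has no atoms.
\end{enumerate}
Some condition of the last kind is needed, since for constant weights every
matching is a ground state.

Our main result, Theorem~\ref{thm:shape}, says that under either hypothesis the
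height function has a deterministic limit shape in every domain.

For uniform domino tilings this is the theorem of Cohn, Kenyon and Propp
\cite{CKP}. Periodic weights are treated in \cite{KOS,She,Kuc}. Independent
random weights have long been used in physics to model vortex lines in a
disordered film \cite{ZLH,Perret}, but rigorous work is recent. Bufetov, Petrov
and Zografos \cite{BPZ} found limit shapes for Aztec diamonds whose random
weights depend on one coordinate only. Moulard and Toninelli \cite{MT} studied
the free energy and correlations for layered disorder. Duits and Van Peski
\cite{DVP} discovered a family of independent Gamma weights that is preserved by
domino shuffling, and determined its free energy and the fluctuations of its
turning points. To our knowledge, the existence of a limit shape has remained
open for disorder that is independent in both directions, even in this solvable
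family, and also for ground states.

\subsection*{The surface tension}

A quenched pressure $P(B)$, depending on a magnetic field $B\in\R^2$, exists by
subadditivity. Its Legendre transform is the surface tension $\sigma$. The
difficulty is that $\sigma$ might have a flat piece, in which case the
variational problem need not select a shape. Theorem~\ref{thm:diff} excludes
this by showing that $P$ is differentiable everywhere.

The reason depends on the temperature. For $\beta<\infty$ we approximate the
environment by periodic ones. All of these satisfy the same Monge--Amp\`ere
inequality, whatever the period and the weights. The inequality survives in the
limit, and in two dimensions it forbids flat pieces.

This inequality degenerates as $\beta\to\infty$. At zero temperature a flat
piece would produce two ground states that differ along many infinite paths. We
show that the weight of an edge on such a path could then be computed from the
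two ground states and the remaining weights. This is impossible for a
continuous law.

\subsection*{The variational limit}

The passage from $\sigma$ to a limit theorem follows Narayanan's analysis of the
tropical octahedron recurrence with GUE data \cite{Nar26}, which builds on
\cite{Nar25}. There the value of the recurrence is a maximum over tilings with
random weights, and its limit is found without solving the tiling problem. One
defines a surface tension from the local law of the weights, contracts heights
so that their slopes become interior, inserts local optimizers into a global
background, and concludes by compactness. That work identifies the optimal
value and makes no claim that the optimal height is unique. We apply the same
scheme to a stationary environment at every temperature, and use
Theorem~\ref{thm:diff} to identify the height itself.

\subsection*{Dependence on earlier work}

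The one deep external input is Theorem~\ref{thm:KOS}, due to Kenyon, Okounkov
and Sheffield \cite{KOS} together with Mikhalkin and Rullg\aa rd \cite{MR}. The
deduction of strict convexity from a Monge--Amp\`ere lower bound is
Alexandrov's \cite{Ale}; we include a proof because we also need it at the
boundary. The contraction in Proposition~\ref{prop:torus} is the path
modification of \cite{Nar26,Nar25}, and Lemma~\ref{lem:insert} is a version of
the patching in \cite{CKP,Nar26}. Lemma~\ref{lem:flat} is the usual
G\"artner--Ellis argument.

Sheffield \cite{She} proved strict convexity for periodic potentials at positive
temperature by studying the infinite level lines between two states, with a
counting argument of Burton--Keane type \cite{BK}. Step~IV starts from the same
picture. Infinite disagreement paths between ground states also appear in
\cite{NS,KR}. Variational principles in other random settings are proved in
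\cite{KMT,Sjo}, and uniqueness of minimizers for smooth surface tensions in
\cite{DS}. What is new here is the use of the Monge--Amp\`ere inequality for
quenched disorder, the reconstruction argument of Step~IV, and the resulting
limit shape theorem.

\subsection*{Organization}

Part~I constructs the surface tension and proves that the pressure is
differentiable. Part~II proves uniqueness of the minimizer and convergence of
the height function.

\part{The surface tension}

\section{Setup, terminology, and the main theorem}

Let $G$ be a connected bipartite graph embedded in the plane, with bounded
faces. We assume that $G$ and its colouring are invariant under $\Z^2$, with
finite quotient. We also assume that there is a periodic function $x^*$ on the
edges, with values in $(0,1)$, whose sum at each vertex is $1$. For the square
and hexagonal lattices one can take $1/4$ and $1/3$. Each face is identified
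with a point inside it, chosen periodically. Constants $C,c>0$ depend only on
these data unless stated otherwise.

\subsection*{Heights and slopes}

Orient each edge $e$ from white to black, and let $e^l,e^r$ be the faces on its
left and right. A real function $H$ on faces defines numbers
\begin{equation}\label{eq:height}
 x_e=x_e^*+H(e^l)-H(e^r),
\end{equation}
which sum to $1$ at every vertex. Every family $(x_e)$ with these vertex sums
arises in this way, from an $H$ that is unique up to a constant. Call $H$
\emph{admissible} if all $x_e\ge0$, that is, if $x$ is a fractional perfect
matching. Equivalently,
\[
 H(f')-H(f)\le d(f,f')\qquad\text{for all faces }f,f',
\]
where $d$ is the directed dual distance in which the step from $e^l$ to $e^r$
has length $x_e^*$. The dual steps around a vertex form a directed cycle, so
$c|f-f'|\le d(f,f')\le C|f-f'|+C$. Admissibility is preserved by maxima, minima
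and convex combinations, and constants are admissible.

By Birkhoff's theorem on the quotient graph there is a periodic perfect
matching. Let $r$ be its height. A \emph{height function} is an admissible $H$
with $H-r$ integer-valued. Height functions modulo integers correspond to
perfect matchings of $G$. For a real function $a$, let $\rd a(f)$ be the largest
element of $r(f)+\Z$ that does not exceed $a(f)$. Since
$d(f,f')\in r(f')-r(f)+\Z$, we have two standard facts.
\begin{itemize}
\item If $a$ is admissible, then $\rd a$ is a height function.
\item If $H\in r+\Z$ satisfies $H(f')-H(f)\le d(f,f')$ on a finite set of faces,
then $\min_f\{H(f)+d(f,\cdot)\}$ extends it to a height function.
\end{itemize}

The height of a periodic fractional matching has the form $s\cdot f+\chi(f)$
with $\chi$ periodic. The possible \emph{slopes} $s$ form a convex polygon $N$,
a translate of the Newton polygon. It contains $0$ in its interior, because
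$f\mapsto s\cdot f$ is admissible for small $s$. By triangulating $N$ and
interpolating linearly, choose admissible functions
\[
 a_s(f)=s\cdot f+\chi_s(f),\qquad s\in N,
\]
with $\chi_s$ periodic and Lipschitz in $s$.

For finite $\Lambda\subset\Z^2$, let $E(\Lambda)$ be the set of edges whose
white endpoint lies in $\Lambda+[0,1)^2$. The \emph{faces of $\Lambda$} are
those bordering these edges. Put $\Lambda_\ell=\{0,\dots,\ell-1\}^2$. Fix a face
$f_0$ and dual paths from $f_0$ to $f_0+\mathbf e_1$ and to $f_0+\mathbf e_2$.
Summing \eqref{eq:height} along all translates of these paths gives periodic
vectors $k_e\in\R^2$ with the following property. The \emph{flux}
\[
 K_\Lambda(M)=\sum_{e\in E(\Lambda)}(\1_M(e)-x_e^*)\,k_e
\]
of a matching with height $H$ through a square $\Lambda$ of side $\ell$ has
coordinates
\begin{equation}\label{eq:flux}
 K_\Lambda(M)_i=\sum_{z\in\Lambda}
 \big[H(f_0+z+\mathbf e_i)-H(f_0+z)\big]+O(\ell).
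\end{equation}
A periodic fractional matching $x$ has slope
$\sum_{e\in E(\Lambda_1)}(x_e-x_e^*)k_e$. The averages of $\1_M$ over the
translations in large squares have only periodic fractional matchings as limit
points. Hence
\begin{equation}\label{eq:inN}
 \sup_M\operatorname{dist}\big(\ell^{-2}K_{\Lambda_\ell}(M),N\big)
 \longrightarrow0 .
\end{equation}

\subsection*{The pressure}

For a finite family of reals, put $\smax_i t_i=\beta^{-1}\log\sum_ie^{\beta
t_i}$ if $\beta<\infty$, and $\smax_i t_i=\max_it_i$ if $\beta=\infty$. A
\emph{local state} on $\Lambda$ is the restriction to $E(\Lambda)$ of a perfect
matching of $G$. For $B\in\R^2$, its \emph{weight in the field $B$} is
\[
 W_\Lambda^B(M)=\sum_{e\in M\cap E(\Lambda)}\omega_e+B\cdot K_\Lambda(M).
\]
Let $F_\Lambda(B)$ be the $\smax$ of $W^B_\Lambda$ over all local states. Define
\[
 P(B)=\inf_{\ell\ge1}\ell^{-2}\,\EE F_{\Lambda_\ell}(B),
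 \qquad
 \sigma(s)=\sup_{B\in\R^2}\{B\cdot s-P(B)\}.
\]
We write $\partial P$ for the subdifferential and $|\cdot|$ for area.

\begin{theorem}[Main theorem of Part I]\label{thm:diff}
Under \textup{(H1)} or \textup{(H2)}, the pressure $P$ is differentiable at
every point of $\R^2$. In particular, $\sigma$ is strictly convex in the
interior of $N$. Under \textup{(H1)}, every Borel set $A\subset\R^2$ satisfies
\begin{equation}\label{eq:MA}
 |\partial P(A)|\le\beta^2\pi^{-2}|A|.
\end{equation}
\end{theorem}

\subsection*{Proof strategy}

Step~I shows that almost affine states dominate at every point where $P$ is
differentiable. Such points are dense, by convexity. Step~II uses these states
to approximate $P$ by pressures on tori. Steps~III and~IV prove
differentiability at all points, under (H1) and (H2) respectively.

Under both hypotheses $\omega$ is ergodic. We use Wiener's ergodic theorem in
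the following form. If $X$ is an integrable function of the environment, $X_z$
is its translate by $z$, and $U$ is a finite union of rectangles, then
\begin{equation}\label{eq:erg}
 n^{-2}\sum_{z\in nU\cap\Z^2}X_z\longrightarrow|U|\,\EE X
 \qquad\text{almost surely.}
\end{equation}
In particular, the sum of $|\omega_e|$ over the edges within bounded distance of
$n\,\partial U$ is almost surely $o(n^2)$. Squares in $\R^2$ are taken half-open,
and $nU$ also denotes the set of lattice points in $nU$.

\section{Step I: Flat states}

\paragraph{Goal of Step I.}
We establish the thermodynamic limit and locate the states that carry it.

\begin{lemma}\label{lem:pressure}
The function $P$ is convex and Lipschitz, and
$\ell^{-2}F_{\Lambda_\ell}(B)\to P(B)$ in $L^1$. For every square $Q$ and every
$B$, almost surely
\begin{equation}\label{eq:upper}
 \limsup_{n\to\infty} n^{-2}F_{nQ}(B)\le|Q|\,P(B).
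\end{equation}
The function $\sigma$ is convex and lower semicontinuous. It is bounded on $N$
and equal to $+\infty$ outside $N$.
\end{lemma}

\begin{proof}
A local state on a disjoint union is determined by its restrictions to the
parts, so $F$ is subadditive in $\Lambda$. Moreover,
\begin{equation}\label{eq:crude}
 |F_\Lambda(B)|\le\sum_{e\in E(\Lambda)}\big(|\omega_e|+C_{\beta,B}\big).
\end{equation}
Cut $nQ$ along a grid of $\ell$-squares, apply subadditivity, and average over
the $\ell^2$ positions of the grid. By \eqref{eq:erg}, the upper limit in
\eqref{eq:upper} is at most $|Q|\ell^{-2}\EE F_{\Lambda_\ell}(B)$. Taking the
infimum over $\ell$ proves \eqref{eq:upper}.

By \eqref{eq:crude}, the variables $\ell^{-2}F_{\Lambda_\ell}(B)-P(B)$ are
uniformly integrable. Their positive parts therefore tend to zero in $L^1$.
Their means are nonnegative, so they tend to zero in $L^1$ themselves. Convexity
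and the Lipschitz bound are inherited from $F$.

Finally, \eqref{eq:inN} and the test states $\rd{a_s}$ show that
$P(B)-\max_{s\in N}B\cdot s$ is bounded on $\R^2$. This gives the assertions
about $\sigma$.
\end{proof}

A local state on a square $\Lambda$ of side $\ell$ is \emph{$(s,\delta)$-flat}
if it extends to a matching whose height is within $\delta\ell$ of an affine
function of slope $s$ on the faces of $\Lambda$. Let $F^{s,\delta}_\Lambda(B)$
be the $\smax$ of $W^B_\Lambda$ over these states. For $s\in N$ and large
$\ell$ there is at least one, namely $\rd{a_s}$.

\begin{lemma}[Flat states dominate]\label{lem:flat}
Suppose that $P$ is differentiable at $B$, and put $s=\nabla P(B)$. Then, for
every $\delta>0$,
\[
 \ell^{-2}F_{\Lambda_\ell}^{s,\delta}(B)\longrightarrow P(B)
 \qquad\text{in }L^1.
\]
\end{lemma}

\begin{proof}
Divide $\Lambda_\ell$ into $m^2$ squares $\Lambda^i$ of side
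$\lfloor\ell/m\rfloor$ and a remainder of $O(m\ell)$ points. We claim that $m$
can be chosen so that, for large $\ell$, a state is $(s,\delta)$-flat whenever
\[
 \big\||\Lambda^i|^{-1}K_{\Lambda^i}-s\big\|_\infty\le 1/m
 \qquad\text{for all }i.
\]
Otherwise, take counterexamples with $m\to\infty$ and $\ell\ge m^2$. Their
rescaled heights are uniformly Lipschitz. By \eqref{eq:flux}, every limit point
has mean gradient $s$ on every square. It is therefore affine with slope $s$,
which is a contradiction.

A state that is not flat thus satisfies
$v\cdot K_{\Lambda^i}>|\Lambda^i|(v\cdot s+1/m)$ for some $i$ and some
$v\in\{\pm\mathbf e_1,\pm\mathbf e_2\}$. For $t>0$, the $\smax$ over the states
satisfying this inequality is at most
\[
 F_{\Lambda^i}(B+tv)-t|\Lambda^i|(v\cdot s+1/m)
 +\sum_{j\ne i}F_{\Lambda^j}(B)+o(\ell^2),
\]
where the error is understood in probability. Choose $t$ so that
$P(B+tv)\le P(B)+t\,v\cdot s+t/(2m)$ for all four $v$. By
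Lemma~\ref{lem:pressure}, the display is then at most
$\ell^2\big(P(B)-t/(2m^3)+o(1)\big)$.

There are only $4m^2$ pairs $(i,v)$. Hence the flat states alone have $\smax$
equal to $\ell^2(P(B)+o(1))$ in probability. Uniform integrability follows as in
\eqref{eq:crude}.
\end{proof}

\paragraph{Output of Step I.}
At a point of differentiability, the free boundary condition may be replaced by
an almost affine one.

\section{Step II: Periodic approximation}

\paragraph{Goal of Step II.}
We glue flat states together and compare $P$ with pressures on tori.

Call a real function $a$ on faces \emph{$\eta$-slack} if
$a(e^r)-a(e^l)\le(1-\eta)x_e^*$ for every edge under consideration.

\begin{lemma}[Insertion]\label{lem:insert}
Let $\Lambda$ be a square of side $\ell\ge1/\delta$, and let $a$ be $\eta$-slack
near $\Lambda$. Let $H$ be a height function with $|H-a|\le\delta\ell$ on the
faces of $\Lambda$. Then $\rd a$ can be modified to a height function
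$\widetilde H$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item every edge bordering a modified face belongs to $E(\Lambda)$;
\item $|\widetilde H-a|\le\delta\ell+1$;
\item the matchings of $H$ and $\widetilde H$ differ on at most
$C\delta\ell^2/\eta$ edges of $E(\Lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\psi(f)=c\eta\,\big(\operatorname{dist}(f,\R^2\setminus
(\Lambda+[0,1)^2))-C_0\big)_+$. For small $c$ the functions $a\pm\psi$ are
admissible. Define
\[
 \widetilde H=\max\big\{\rd{a-\psi},\ \min\{H,\rd{a+\psi}\}\big\}.
\]
This equals $\rd a$ where $\psi=0$, which gives (i) for large $C_0$. It lies
between $H$ and $\rd a$, which gives (ii). It equals $H$ where
$\psi\ge\delta\ell+1$, which gives (iii).
\end{proof}

By (i), insertions in disjoint squares can be made independently.

To measure the cost of a modification, let $\mathcal E_\theta$ be the family of
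subsets of $E(\Lambda)$ with at most $\theta\ell^2$ elements. Put
\[
 R_\theta(\Lambda)=\max_{A\in\mathcal E_\theta}\sum_{e\in A}
 \big(|\omega_e|+|B\cdot k_e|\big)+\beta^{-1}\log|\mathcal E_\theta|.
\]
Suppose that each state in a family is changed on at most $\theta\ell^2$ edges.
Each image has at most $|\mathcal E_\theta|$ preimages, so the $\smax$ of the
weight decreases by at most $R_\theta(\Lambda)$. Truncating $|\omega_e|$ and
using the entropy bound for binomial coefficients gives
\begin{equation}\label{eq:cost}
 \lim_{\theta\to0}\limsup_{\ell\to\infty}\ell^{-2}\,\EE R_\theta(\Lambda_\ell)=0.
\end{equation}

Now extend the weights on $E(\Lambda_\ell)$ periodically. Let
$\Pi_{\ell,m}(B)$ be $(m\ell)^{-2}$ times the $\smax$ of the weight in the field
$B$ over the perfect matchings of the torus $G/m\ell\Z^2$.

\begin{proposition}\label{prop:torus}
For every $B$, we have $\sup_m|\Pi_{\ell,m}(B)-P(B)|\to0$ in $L^1$ as
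$\ell\to\infty$.
\end{proposition}

\begin{proof}
A matching of the torus restricts to a local state on each of its $m^2$ blocks.
Hence $\Pi_{\ell,m}(B)\le\ell^{-2}F_{\Lambda_\ell}(B)$.

All these functions are uniformly Lipschitz in $B$. It therefore suffices to
prove the lower bound when $P$ is differentiable at $B$. Put $s=\nabla P(B)$,
which may lie on $\partial N$. Fix $0<\eta<1/2$ and put $\delta=\eta^2$.

Take an $(s,\delta)$-flat state. Normalize its height $H$ so that
$|H-a_s|\le\delta\ell+C$ on the faces of $\Lambda_\ell$. For $t\in[0,1)$,
consider the height function
\[
 H^t=\rd{(1-\eta)H+t}=H+\lfloor t-\eta H\rfloor .
\]
The values of $H$ on adjacent faces differ by at most $1$. So a given edge
changes its status only for a set of $t$ of measure at most $\eta$. Choose $t$
for which at most $C\eta\ell^2$ edges of $E(\Lambda_\ell)$ change.

Let $s^0$ be the slope of $r$. Choose $s'\in N$ with $|s'-s|\le C/\ell$ and
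$\ell((1-\eta)s'-s^0)\in\Z^2$, and put $a=(1-\eta)a_{s'}$. This function is
$\eta$-slack, and $\rd a$ defines an $\ell$-periodic matching. Also
$|H^t-a|\le\delta\ell+C$ on the faces of $\Lambda_\ell$. Insert $H^t$ into
$\rd a$ by Lemma~\ref{lem:insert}. For large $\ell$, the original state has now
been changed on at most $C\eta\ell^2$ edges in all.

We can do this independently in each block of the torus. Thus, for all $m$,
\[
 \Pi_{\ell,m}(B)\ge\ell^{-2}
 \big(F_{\Lambda_\ell}^{s,\delta}(B)-R_{C\eta}(\Lambda_\ell)\big).
\]
Apply Lemma~\ref{lem:flat} and \eqref{eq:cost}, and let $\eta\to0$.
\end{proof}

\paragraph{Output of Step II.}
The quenched pressure is a limit of pressures of periodic environments.

\section{Step III: Positive temperature}

\paragraph{Goal of Step III.}
We prove Theorem~\ref{thm:diff} under (H1), starting from the following result.

\begin{theorem}[\cite{KOS,MR}]\label{thm:KOS}
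Give a periodic planar bipartite graph positive periodic edge weights. Let
$Z_m(B)$ be the partition function of the torus made of $m\times m$ fundamental
domains, where a matching whose height changes by $h_1,h_2$ around the two
cycles receives the extra factor $e^{m(B_1h_1+B_2h_2)}$. Then
$\mathcal R(B)=\lim_m m^{-2}\log Z_m(B)$ exists, and
\[
 |\partial\mathcal R(A)|\le\pi^{-2}|A|\qquad\text{for every Borel set }A.
\]
\end{theorem}

Up to an affine term and a symmetry of the coordinates, $\mathcal R$ is the
Ronkin function of the characteristic polynomial \cite[Theorem~3.5]{KOS}. The
spectral curve is a Harnack curve \cite[Theorem~5.1]{KOS}. For such a curve, the
Monge--Amp\`ere measure of the Ronkin function is $\pi^{-2}$ times area on the
amoeba; see \cite{MR} and \cite[\S5.3]{KOS}.

\begin{proof}[Proof of Theorem~\ref{thm:diff} under \textup{(H1)}]
Apply Theorem~\ref{thm:KOS} to the weights $e^{\beta\omega_e}$ with fundamental
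domain $\Lambda_\ell$. The limit $\Pi_\ell=\lim_m\Pi_{\ell,m}$ equals
$\beta^{-1}\ell^{-2}\mathcal R(\beta\ell B)$ up to an affine term. It therefore
satisfies \eqref{eq:MA}, with a constant that does not depend on $\ell$ or
$\omega$.

By Proposition~\ref{prop:torus}, there are an environment and a subsequence
along which $\Pi_\ell\to P$ at all rational points, and hence locally uniformly.
Monge--Amp\`ere measures converge weakly under locally uniform convergence of
convex functions \cite[Proposition~2.6]{Fig}. This proves \eqref{eq:MA}.

If $A$ is a compact subset of the interior of $N$, then
$A\subset\partial P(\partial\sigma(A))$. Consequently
\begin{equation}\label{eq:dualMA}
 |\partial\sigma(A)|\ge\pi^2\beta^{-2}|A|.
\end{equation}

Suppose that $\partial P(B)$ contains a segment. The function
$\sigma(s)-B\cdot s+P(B)$ is nonnegative and vanishes on that segment. Choose
affine coordinates $(p,q)$ in which the segment is $[-1,1]\times\{0\}$ and
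$(0,1)\in N$. The function has a finite right derivative $\lambda\ge0$ in $q$ at
the origin. Subtract $\lambda q$, and call the result $\tau$. Then
\[
 \tau(p,0)=0\quad(|p|\le1),\qquad 0\le\tau(0,q)=o(q)\quad(q\downarrow0).
\]
For $|p|\le1/2$ and small $q>0$, convexity gives
\[
 0\le2\tau(0,q/2)\le\tau(p,q)\le\tfrac12\tau(0,2q).
\]
Thus the oscillation of $\tau$ on $[-\frac12,\frac12]\times[0,h]$ is $o(h)$.

It follows that the subgradients of $\tau$ on
$A_h=[-\frac14,\frac14]\times[\frac h4,\frac h2]$ lie in a rectangle with sides
$o(h)$ and $o(1)$. So $|\partial\sigma(A_h)|=o(h)$, whereas $|A_h|$ is
proportional to $h$. This contradicts \eqref{eq:dualMA}.
\end{proof}

\section{Step IV: Zero temperature}

\paragraph{Goal of Step IV.}
We prove Theorem~\ref{thm:diff} under (H2). A corner of $P$ gives two stationary
ground states with different slopes and a common dual solution. We show that no
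such pair exists.

For a walk $\Gamma$ in $G$ and a function $w$ on edges, let $\alt(w;\Gamma)$ be
the sum of $\pm w_e$ along $\Gamma$. The sign is $+$ when $e$ is traversed from
white to black. Call an edge \emph{diffuse} if the law of its weight has no
atoms.

\begin{lemma}[Coexisting ground states]\label{lem:coexist}
Suppose that $P$ is not differentiable at $B$, and put
$w_e=\omega_e+B\cdot k_e$. There is a stationary coupling of $\omega$ with two
perfect matchings $M^+,M^-$ and numbers $y_e\ge0$ such that:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\EE y_e<\infty$, and $y$ vanishes on $M^+\cup M^-$;
\item $\alt(w+y;\Gamma)=0$ for every closed walk $\Gamma$;
\item $\sum_{e\in E(\Lambda_1)}\big(\PP(e\in M^+)-\PP(e\in M^-)\big)k_e\ne0$;
\item if $e$ is diffuse, then $\PP(\omega_e=\Phi)=0$ for every measurable
function $\Phi$ of $M^+$, $M^-$ and $(\omega_{e'})_{e'\ne e}$.
\end{enumerate}
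\end{lemma}

\begin{proof}
There are a unit vector $v$ and $\Delta>0$ such that
\[
 P(B+tv)+P(B-tv)-2P(B)\ge\Delta t\qquad(t>0).
\]
Let $t\to0$ along a sequence. By Proposition~\ref{prop:torus}, choose
$\ell=\ell(t)\to\infty$ so that $\EE|\Pi_{\ell,1}-P|\le t^2$ at the three points
$B$ and $B\pm tv$.

Let $M^0$ and $M^\pm$ be the ground states of the torus $G/\ell\Z^2$ in the
fields $B$ and $B\pm tv$. They are almost surely unique, because every cycle of
the torus lifts to a cycle or an infinite self-avoiding path and so contains a
diffuse edge. Using $M^\pm$ as competitors in the field $B$ gives
\begin{equation}\label{eq:gap}
 \ell^{-2}\,\EE\;v\cdot\big(K_{\Lambda_\ell}(M^+)-K_{\Lambda_\ell}(M^-)\big)
 \ge\Delta-4t.
\end{equation}
Using $M^0$ as a competitor in the fields $B\pm tv$ gives
$w(M^0)-w(M^\pm)\le Ct\ell^2$.

By duality for bipartite matching, there are numbers $u$ on the vertices of the
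torus such that
\[
 y_e:=u(b)+u(b')-w_e\ge0\qquad(e=bb'),
\]
with equality on $M^0$. Among the possible vectors $y$, take the one of least
Euclidean norm. This choice commutes with translations. Property (b) holds by
telescoping.

Every fractional perfect matching $x$ of the torus satisfies
\[
 \sum_ex_ey_e=w(M^0)-\sum_ex_ew_e.
\]
Take $x=x^*$ and then $x=\1_{M^\pm}$. By translation invariance,
\[
 \EE y_e\le C',\qquad \EE\big[y_e\1_{M^\pm}(e)\big]\le Ct,
\]
where $C'$ depends on $B$ and on the laws, but not on $t$.

Lift $(\omega,M^+,M^-,y)$ to $G$. These laws are stationary and tight, so we may
take a subsequential weak limit. Its $\omega$-marginal is the original law.
Properties (a) and (b) pass to the limit, and \eqref{eq:gap} gives (c).

For (d), return to the torus and fix every weight except $\omega_e$. A ground
state is either the best matching containing $e$ or the best one avoiding $e$,
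and neither candidate depends on $\omega_e$. So the pair $(M^+,M^-)$ takes at
most four values as $\omega_e$ varies. Let $\Phi$ be continuous and depend on
finitely many coordinates. Then, for large $\ell$,
\[
 \PP(|\omega_e-\Phi|<\varepsilon)\le
 4\sup_{b\in\R}\PP(|\omega_e-b|<\varepsilon).
\]
The event on the left is open, so the inequality also holds in the limit. Every
measurable $\Phi$ is a limit in probability of such functions. Hence
$\PP(\omega_e=\Phi)$ is bounded by the right side, which tends to zero with
$\varepsilon$.
\end{proof}

\begin{lemma}[Reconstruction]\label{lem:reconstruct}
In a stationary coupling satisfying \textup{(a)}, \textup{(b)} and \textup{(d)},
the symmetric difference $M^+\triangle M^-$ is almost surely either empty or a
single bi-infinite path.
\end{lemma}

\begin{proof}
The symmetric difference is a disjoint union of cycles and bi-infinite paths. On
any such cycle $\Gamma$, (a) and (b) give $\alt(w;\Gamma)=0$. This has
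probability zero, since $\Gamma$ contains a diffuse edge. So only bi-infinite
paths occur, and we call them \emph{lines}. Orient each line so that its
$M^+$-edges run from white to black. Suppose that, with positive probability,
there are at least two lines.

\smallskip\noindent\emph{Rungs.}
From each vertex, follow a shortest path to the union of the lines. At each
step, use the first available edge in a fixed periodic order. The vertices led
in this way to a line $\gamma$ form an infinite connected set, the \emph{cell}
of $\gamma$.

An oriented edge from the cell of $\gamma$ to the cell of another line $\gamma'$,
together with the shortest paths from its two ends, forms a walk from $\gamma$ to
$\gamma'$. This walk contains no edge of any line. Call it a \emph{rung} if its
length is at most $L$, where $L$ is fixed so that rungs exist with positive
probability. Order the rungs from $\gamma$ to $\gamma'$ by the position of their
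starting points along $\gamma$. Break the finitely many ties at each starting
point by a periodic rule.

We claim that almost surely no such family of rungs has a first or a last
member. Every cell that meets a square of side $n$ must cross its boundary, so
only $O(n)$ cells meet the square. Their adjacency graph is a minor of $G$ and
hence planar. Thus only $O(n)$ pairs of them are adjacent, and the square
contains $O(n)$ first or last rungs. By stationarity, their expected number
would be of order $n^2$ if they occurred at all. This proves the claim.

Each nonempty family is therefore a sequence $(\rho_j)_{j\in\Z}$, whose starting
points tend to the two ends of $\gamma$ as $j\to\pm\infty$.

\smallskip\noindent\emph{Averaging along a pair of lines.}
Consider the finite measure on configurations with a marked rung that is
obtained from $\PP$ by summing over the rungs starting in $[0,1)^2$. The map
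$\rho_j\mapsto\rho_{j+1}$ is a bijection on rungs and commutes with
translations. By the mass-transport principle \cite[\S8.1]{LP}, moving the mark
to the next rung and recentring preserves this measure.

The function $\rho\mapsto\alt(y;\rho)$ is integrable, by (a). Its forward and
backward Birkhoff averages therefore have the same limit. Hence almost surely,
for every family,
\begin{equation}\label{eq:birkhoff}
 \frac1n\sum_{j=1}^n\big[\alt(y;\rho_j)-\alt(y;\rho_{-j})\big]\longrightarrow0 .
\end{equation}

\smallskip\noindent\emph{Recovering a weight.}
Let $\Gamma_j$ be the following closed walk. It follows $\gamma$ from the start
of $\rho_{-j}$ to the start of $\rho_j$, traverses $\rho_j$, follows $\gamma'$
to the end of $\rho_{-j}$, and returns along $\rho_{-j}$. Since $y$ vanishes on
lines, the bracket in \eqref{eq:birkhoff} equals $\alt(y;\Gamma_j)$. By (b),
\begin{equation}\label{eq:recover}
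 \frac1n\sum_{j=1}^n\alt(w;\Gamma_j)\longrightarrow0 .
\end{equation}
This relation involves only $\omega$, $M^+$ and $M^-$.

Let $e$ be an edge of $\gamma$. For all large $j$, the walk $\Gamma_j$ traverses
$e$ exactly once, always in the same direction. Thus \eqref{eq:recover} can be
solved for $\omega_e$ in terms of $M^\pm$ and the other weights.

Every line contains a diffuse edge. So some fixed diffuse edge $e$ lies, with
positive probability, on a line from which a rung starts. On this event, choose
$\rho_0$ to be the first such rung in a fixed enumeration of the finite walks.
The resulting formula for $\omega_e$ is measurable, which contradicts (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diff} under \textup{(H2)}]
Suppose that $P$ is not differentiable at $B$, and take the coupling of
Lemma~\ref{lem:coexist}. Let $g$ be the difference between the heights of $M^+$
and $M^-$. By Lemma~\ref{lem:reconstruct}, the oscillation of $g$ is at most
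$1$. By stationarity, $\EE[g(f_0+n\mathbf e_i)-g(f_0)]$ is $n$ times the $i$th
coordinate of the vector in (c). That vector must therefore vanish, which is a
contradiction.
\end{proof}

\section*{Conclusion and dependencies}

Under either hypothesis $P$ is differentiable everywhere. Part~II uses the
preceding lemmas and the following two consequences.
\begin{enumerate}[label=(D\arabic*)]
\item Every interior point $s$ of $N$ equals $\nabla P(B)$ for each
$B\in\partial\sigma(s)$, and then $P(B)-B\cdot s=-\sigma(s)$.
\item If $\sigma$ is affine on a nontrivial segment in $N$, then it has no
subgradient at the midpoint.
\end{enumerate}
For (D2), a subgradient $B$ at the midpoint would put the whole segment in
$\partial P(B)$. Since subgradients exist at interior points, (D2) includes the
strict convexity asserted in Theorem~\ref{thm:diff}.

\part{The variational limit}

\section{Terminology and the main theorem}

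\paragraph{Regions.}
Let $V_n$ be a finite set of faces, and let $\partial V_n$ consist of the other
faces that share an edge with a face of $V_n$. Prescribe boundary values $b_n$
on $\partial V_n$. A \emph{configuration} is a function $H$ on
$V_n\cup\partial V_n$ such that $H-r$ is integer-valued, $H=b_n$ on
$\partial V_n$, and \eqref{eq:height} gives $x_e\in\{0,1\}$ for every edge
bordering a face of $V_n$. Its weight is $\sum_e\omega_ex_e$ over these edges.
Domino and lozenge tilings of simply connected regions are of this form. For
$\beta<\infty$, let $\mu_n^\omega$ be the Gibbs measure on configurations.

Let $D\subset\R^2$ be bounded and open, and let $\varphi:\R^2\to\R$ be
continuous. We assume that configurations exist, that $V_n/n\to\overline D$ and
$\partial V_n/n\to\partial D$ in the Hausdorff metric, and that
\[
 \max_{f\in\partial V_n}\big|b_n(f)/n-\varphi(f/n)\big|\longrightarrow0.
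\]
No regularity of $\partial D$ is required.

\paragraph{Continuum heights.}
Let $\A$ be the set of continuous functions on $\R^2$ that equal $\varphi$
outside $D$ and are locally Lipschitz in $D$, with gradient in $N$ almost
everywhere. For $h\in\A$, put
\[
 \mathcal S(h)=\int_D\sigma(\nabla h),\qquad
 \|H-h\|_n=\max_{f\in V_n}\big|H(f)/n-h(f/n)\big|.
\]

\begin{theorem}[Main theorem of Part II]\label{thm:shape}
Assume \textup{(H1)} or \textup{(H2)}. Then $\mathcal S$ has a unique minimizer
$h^*$ in $\A$. For every $\varepsilon>0$, the following holds.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Under \textup{(H1)}, there is a deterministic $c_\varepsilon>0$ such that,
almost surely, for all large $n$,
\[
 \boxed{\ \mu_n^\omega\big(\|H-h^*\|_n>\varepsilon\big)
 \le e^{-c_\varepsilon n^2}.\ }
\]
\item Under \textup{(H2)}, almost surely, for all large $n$, every ground state
satisfies $\|H-h^*\|_n\le\varepsilon$.
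\end{enumerate}
\end{theorem}

\begin{corollary}
Domino tilings of the Aztec diamond and lozenge tilings of a hexagon have a
deterministic limit shape whenever the edge weights are i.i.d., positive, and
have integrable logarithm. So does the Gamma-disordered Aztec diamond of
\cite{DVP} with constant parameters. If the i.i.d.\ law has no atoms, the most
likely tiling also has a deterministic limit shape.
\end{corollary}

\section{Existence and uniqueness of the minimizer}

\begin{lemma}\label{lem:compact}
The set $\A$ is nonempty and compact in the uniform norm, and
\[
 \max_H\ \inf_{h\in\A}\|H-h\|_n\longrightarrow0,
\]
where the maximum is over all configurations.
\end{lemma}

\begin{proof}
Fix a ball whose closure lies in $D$. For large $n$, its dilate contains a face
of $V_n$ and is at distance of order $n$ from $\partial V_n$. So all its faces
belong to $V_n$.

A configuration changes by at most $1$ between adjacent faces. Hence every
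sequence of rescaled configurations has a subsequence converging locally
uniformly in $D$ to a locally Lipschitz function $h$. By \eqref{eq:flux} and
\eqref{eq:inN}, the mean gradient of $h$ on every sufficiently small square lies
in $N$. Thus $\nabla h\in N$ almost everywhere.

Following a straight dual path to the boundary shows that each $f\in V_n$ has a
face $f'\in\partial V_n$ with
\[
 |f-f'|+|H(f)-b_n(f')|\le C\operatorname{dist}(f,\partial V_n)+C.
\]
So $h$ extends continuously by $\varphi$, and the convergence holds in
$\|\cdot\|_n$. The same interior and boundary estimates hold for members of
$\A$. Since $N$ is closed and convex, $\A$ is closed, and hence compact.
\end{proof}

The surface tension may be affine along the sides of $N$. Strict convexity in
the interior is therefore not enough for the next statement, and we use (D2).

\begin{proposition}\label{prop:unique}
The functional $\mathcal S$ has exactly one minimizer in $\A$.
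\end{proposition}

\begin{proof}
Since $\sigma$ is convex and lower semicontinuous, $\mathcal S$ is lower
semicontinuous on $\A$. So a minimizer exists.

Let $h_1\ne h_2$ be two minimizers, and put $\bar h=(h_1+h_2)/2$. Then $\bar h$
is a minimizer too, and $\sigma$ is affine on $[\nabla h_1,\nabla h_2]$ almost
everywhere. The set $\Sigma=\{\nabla h_1\ne\nabla h_2\}$ has positive area. By
(D2), $\sigma$ has no subgradient at $\nabla\bar h$ almost everywhere on
$\Sigma$. At such a slope, its one-sided derivative toward any interior point of
$N$ is $-\infty$ \cite[Theorem~23.3]{Roc}.

Let $h'$ be the pointwise median of $h_1$, $h_2$ and $(1-\eta)\bar h$. Then
$h'\in\A$. On the open set
\[
 O_\eta=\Big\{|h_1-h_2|>2\eta\sup_D|\bar h|\Big\},
\]
we have $h'=(1-\eta)\bar h$, so $\nabla h'$ is interior to $N$. The gradient of
$h_1-h_2$ vanishes almost everywhere on its zero set. Hence
$|\Sigma\cap O_\eta|>0$ for small $\eta>0$.

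As $t\downarrow0$, the quotients
\[
 t^{-1}\big[\sigma(\nabla\bar h+t\nabla(h'-\bar h))-\sigma(\nabla\bar h)\big]
\]
decrease. They are bounded above, and they tend to $-\infty$ on
$\Sigma\cap O_\eta$. By monotone convergence,
$\mathcal S(\bar h+t(h'-\bar h))<\mathcal S(\bar h)$ for small $t$. This is a
contradiction.
\end{proof}

\section{Localization}

\begin{proposition}\label{prop:local}
Let $h\in\A$ with $h\ne h^*$. There are deterministic $\delta_h,c_h>0$ such
that, almost surely, for all large $n$, the set $\{\|H-h\|_n<\delta_h\}$ has
$\mu_n^\omega$-probability at most $e^{-c_hn^2}$ under \textup{(H1)}, and
contains no ground state under \textup{(H2)}.
\end{proposition}

\begin{proof}
In this proof, $C$ may also depend on $\beta$, $D$ and the law of $\omega$.

We have $\mathcal S(h)>\mathcal S(h^*)$, and $\nabla h=\nabla h^*$ almost
everywhere on $\{h=h^*\}$. So $\sigma(\nabla h)-\sigma(\nabla h^*)$ has positive
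integral over $\{h^*>h\}$ or over $\{h^*<h\}$. We treat the first case. The
second is the same, with minima in place of maxima.

Choose a small $\zeta>0$ such that, with $g=h^*-\zeta$ and $O=\{g>h\}$,
\[
 \Delta:=\int_O\big[\sigma(\nabla h)-\sigma(\nabla g)\big]>0,
 \qquad |\{g=h\}|=0.
\]
The set $\{g\ge h\}$ is a compact subset of $D$.

Fix an accuracy $\xi>0$ and take a fine square grid. Let $U$ be the union of the
grid squares whose closures lie in $O$. Let $U'\Subset D$ be a union of grid
squares that contains $\{g\ge h\}$ in its interior. Write $s_Q$ for the mean of
$\nabla h$ on a square $Q$. If the grid is fine enough, we can arrange that
\begin{equation}\label{eq:mesh}
 |U'\setminus U|<\xi,\qquad
 \sum_{Q\subset U}|Q|\,\sigma(s_Q)\ge\int_O\sigma(\nabla h)-\xi.
\end{equation}
The second inequality follows from Lebesgue differentiation, lower
semicontinuity and Fatou's lemma. Choose $B_Q$ with
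$B_Q\cdot s_Q-P(B_Q)\ge\sigma(s_Q)-\xi$. Finally, choose $\delta>0$ so small
that
\begin{equation}\label{eq:separate}
 g>h+3\delta\ \text{ on }\overline U,\qquad
 g<h-3\delta\ \text{ on }\partial U',
\end{equation}
and that $\delta\sum_{Q\subset U}|B_Q|\,|Q|^{1/2}<\xi$.

\smallskip\noindent\emph{Upper bound.}
A $d$-geodesic between two faces of $nQ$ stays within distance
$Cn|Q|^{1/2}+C$ of $nQ$. For a fine grid it therefore stays in $V_n$. By the
extension property, every configuration restricts to a local state on $nQ$.

If $\|H-h\|_n<\delta$, then \eqref{eq:flux} gives
$K_{nQ}=n^2|Q|s_Q+O(\delta|Q|^{1/2}n^2+n)$. Apply \eqref{eq:upper} in the field
$B_Q$ on each square, and use \eqref{eq:mesh}. Almost surely, for large $n$, the
restrictions to $E(nU)$ of all such configurations satisfy
\begin{equation}\label{eq:UB}
 \smax W^0_{nU}\le n^2\Big(-\int_O\sigma(\nabla h)+C\xi\Big).
\end{equation}

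\smallskip\noindent\emph{Lower bound.}
We construct a family $\mathcal F_n$ of height functions on a neighbourhood of
$nU'$. All of them will be within $\delta n$ of $ng(\cdot/n)$, their
restrictions to $E(nU)$ will be distinct, and
\begin{equation}\label{eq:LB}
 \smax_{\mathcal F_n}W^0_{nU}\ge n^2\Big(-\int_O\sigma(\nabla g)-C\xi\Big).
\end{equation}

Let $v$ be a mollification of $g$ near $\overline{U'}$, and put
$v_\eta=(1-\eta)v$. Take $\eta$ and the radius of mollification small. By
Jensen's inequality and convexity of $\sigma$, we may assume that
\[
 |v_\eta-g|<\delta/2\ \text{ near }\overline{U'},\qquad
 \int_U\sigma(\nabla v_\eta)\le\int_O\sigma(\nabla g)+C\xi .
\]
Define the background
\[
 a(f)=(1-\eta)\big[n\,v(f/n)+\chi_{\nabla v(f/n)}(f)\big].
\]
Across an edge near $f$, its increment differs by $O(1/n)$ from that of
$(1-\eta)a_s$ with $s=\nabla v(f/n)\in N$. So $a$ is $(\eta/2)$-slack for large
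$n$.

Let $\delta'>0$ be small. Subdivide $U$ into squares $Q'$ on which
$\nabla v_\eta$ is within $\delta'$ of a constant $s_{Q'}\in(1-\eta)N$. On
$(1-\eta)N$ the subgradients of $\sigma$ are bounded by a constant $C_\eta$. An
$(s,\delta')$-flat state has flux $\ell^2s+O(\delta'\ell^2+\ell)$. Hence (D1)
and Lemma~\ref{lem:flat} give, for each $s=s_{Q'}$,
\[
 \liminf_{\ell\to\infty}\ell^{-2}\,\EE F^{s,\delta'}_{\Lambda_\ell}(0)
 \ge-\sigma(s)-C_\eta\delta'.
\]

Let $\Lambda$ be an $\ell$-square in $nQ'$, with $\ell\ge1/\delta'$. After an
integer shift, the height of each $(s_{Q'},\delta')$-flat state on $\Lambda$ is
within $C\delta'\ell$ of $a$. Lemma~\ref{lem:insert} inserts it into $\rd a$ at
the cost of changing at most $\theta\ell^2$ edges, where
$\theta=C\delta'/\eta$. The inserted states have $\smax$ at least
\[
 X_{Q'}(\Lambda):=F^{s_{Q'},\delta'}_\Lambda(0)-R_\theta(\Lambda).
\]
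By \eqref{eq:cost}, we can fix $\delta'$ and then $\ell$ so that
\[
 \sum_{Q'}|Q'|\,\ell^{-2}\,\EE X_{Q'}(\Lambda_\ell)
 \ge-\int_U\sigma(\nabla v_\eta)-\xi .
\]

Now take a grid of $\ell$-squares. Make insertions independently in all those
that are contained in some $nQ'$, and keep $\rd a$ elsewhere. Average the sum of
the variables $X_{Q'}(\Lambda)$ over the $\ell^2$ positions of the grid, and
apply \eqref{eq:erg}. The edges outside the chosen $\ell$-squares contribute
$o(n^2)$. So almost surely, for large $n$, some position of the grid gives
\eqref{eq:LB}. All the resulting heights are within $O(\ell)$ of $a$, and hence
within $\delta n$ of $ng(\cdot/n)$.

\smallskip\noindent\emph{Comparison.}
Fix the heights outside $nU'$. Suppose that they extend to a configuration $H_0$
with $\|H_0-h\|_n<\delta$. For $H'\in\mathcal F_n$, replace $H_0$ by
$\max\{H_0,H'\}$ in $nU'$. By \eqref{eq:separate}, nothing changes near
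$n\,\partial U'$, so the result is a configuration. It equals $H'$ on the faces
of $nU$. We thus obtain distinct configurations with the same exterior heights.

The edges that can vary but lie outside $E(nU)$ are within bounded distance of
$n(U'\setminus U)$. Their number and the sum of their $|\omega_e|$ are almost
surely at most $C\xi n^2$ for large $n$.

Under (H1), \eqref{eq:UB} and \eqref{eq:LB} now show that the conditional
probability of $\{\|H-h\|_n<\delta\}$, given the exterior heights, is at most
\[
 \exp\big(-\beta n^2(\Delta-C\xi)\big).
\]
Under (H2), they show that one of the new configurations is heavier than $H_0$
by at least $n^2(\Delta-C\xi)$. It remains to choose $\xi$ with
$C\xi<\Delta/2$ and to put $\delta_h=\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
The minimizer exists and is unique by Proposition~\ref{prop:unique}. Put
$\delta_{h^*}=\varepsilon$, and cover $\A$ by finitely many balls with centres
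$h$ and radii $\delta_h/2$. By Lemma~\ref{lem:compact}, for large $n$ every
configuration satisfies $\|H-h\|_n<\delta_h$ for one of these centres. Apply
Proposition~\ref{prop:local} to each centre other than $h^*$.
\end{proof}

\begin{remark}[Relation to the periodic theory]
For periodic weights, $\sigma$ is given by an explicit integral, and its cusps
correspond to gaseous phases \cite{KOS}. In a random environment we obtain no
such formula. We have not proved that $\sigma$ is differentiable for i.i.d.\
weights, and we make no claim about arctic curves or about the
squared-logarithmic height fluctuations predicted in \cite{ZLH,Perret}.
Lemma~\ref{lem:reconstruct} also leaves open the possibility of a single
disagreement line. It therefore does not prove that the infinite-volume ground
state of a given slope is unique.
\end{remark}

\section*{Disclosure of AI-assisted work}

The arguments and the text of this paper were produced by an AI system.

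\begin{thebibliography}{99}
\bibitem{Ale} A.~D. Alexandrov, Smoothness of the convex surface of bounded
Gaussian curvature, \emph{C. R. (Doklady) Acad. Sci. URSS} 36 (1942).
\bibitem{BPZ} A.~Bufetov, L.~Petrov and P.~Zografos, Domino tilings of the Aztec
diamond in random environment and Schur generating functions, preprint, 2025.
\bibitem{BK} R.~Burton and M.~Keane, Density and uniqueness in percolation,
\emph{Comm. Math. Phys.} 121 (1989).
\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp, A variational principle for
domino tilings, \emph{J. Amer. Math. Soc.} 14 (2001).
\bibitem{DS} D.~De Silva and O.~Savin, Minimizers of convex functionals arising
in random surfaces, \emph{Duke Math. J.} 151 (2010).
\bibitem{DVP} M.~Duits and R.~Van Peski, The Gamma-disordered Aztec diamond,
preprint, 2025.
\bibitem{Fig} A.~Figalli, \emph{The Monge--Amp\`ere Equation and Its
Applications}, European Mathematical Society, 2017.
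\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, Dimers and amoebae,
\emph{Ann. of Math.} 163 (2006).
\bibitem{KMT} A.~Krieger, G.~Menz and M.~Tassy, Homogenization of the
variational principle for discrete random maps, preprint.
\bibitem{KR} K.~Krishnan and G.~Ray, Uniqueness and CLTs for the ground state of
the disordered monomer-dimer model on $\Z^d$, preprint, 2024.
\bibitem{Kuc} N.~Kuchumov, Limit shapes for the dimer model, preprint, 2017.
\bibitem{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks},
Cambridge University Press, 2016.
\bibitem{MR} G.~Mikhalkin and H.~Rullg\aa rd, Amoebas of maximal area,
\emph{Internat. Math. Res. Notices} 2001, no.~9.
\bibitem{MT} Q.~Moulard and F.~Toninelli, Dimers with layered disorder,
preprint, 2025.
\bibitem{Nar25} H.~Narayanan, On the limit of random hives with GUE boundary
conditions, arXiv:2502.06414.
\bibitem{Nar26} H.~Narayanan, Limit of the octahedron recurrence with GUE
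boundary data, arXiv:2610.09121.
\bibitem{NS} C.~Newman and D.~Stein, Are there incongruent ground states in 2D
Edwards--Anderson spin glasses?, \emph{Comm. Math. Phys.} 224 (2001).
\bibitem{Perret} A.~Perret, Z.~Ristivojevic, P.~Le Doussal, G.~Schehr and
K.~Wiese, Super-rough glassy phase of the random field XY model in two
dimensions, \emph{Phys. Rev. Lett.} 109 (2012).
\bibitem{Roc} R.~T. Rockafellar, \emph{Convex Analysis}, Princeton University
Press, 1970.
\bibitem{She} S.~Sheffield, Random surfaces, \emph{Ast\'erisque} 304 (2005).
\bibitem{Sjo} J.~Sj\"ostrand, Monotone subsequences in locally uniform random
permutations, \emph{Ann. Probab.} 51 (2023).
\bibitem{ZLH} C.~Zeng, P.~L. Leath and T.~Hwa, Thermodynamics of mesoscopic
vortex systems in $1+1$ dimensions, \emph{Phys. Rev. Lett.} 83 (1999).
\end{thebibliography}

\end{document}
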